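# The ergodic hypothesis holds for generic quantum spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider translation-invariant quantum spin systems on $\mathbb Z^d$ whose interactions decay like a prescribed power, or faster than every power. We prove that, for a dense $G_\delta$ set of interactions, every translation-invariant stationary state is a mixture of thermal equilibrium states. Consequently every translation-invariant initial state is close to such a mixture at most times. The dynamics is autonomous and Hamiltonian, and there is no restriction on dimension, temperature or initial state. The proof combines an H-theorem for Hamiltonians with weak random couplings and a positive commutator estimate that excludes revivals.

## 1. Introduction

Jakšić, Pillet and Tauber [JPT] formulated the problem of approach to equilibrium for infinite quantum spin systems: when are the long-time averages of a translation-invariant state thermal? Their results describe what must accompany approach to equilibrium. They leave open whether it takes place. We address this question by determining all translation-invariant stationary states of a generic interaction.

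### 1.1 Setting

Each site of $\mathbb Z^d$ carries the space $\mathbb C^q$, and distances are taken in the maximum norm. We write $\mathcal H_X$ and $\mathfrak A_X$ for the Hilbert space and the observables of $X$, $\mathfrak A$ for the quasi-local algebra, and $\tau_x$ for the translations. For a local observable $O$, let $O_X$ be the sum of the translates of $O$ supported in $X$.

Let $\mathcal S$ be the set of translation-invariant states, with a metric for the weak\* topology. Its extreme points are called ergodic. The specific entropy $s$ is affine and upper semicontinuous on $\mathcal S$. See [BR] for background.

All interactions are translation invariant. We put
$$H_\Lambda(\Phi)=\sum_{X\subset\Lambda}\Phi(X),\qquad E_\Phi=\sum_{X\ni0}\frac{\Phi(X)}{|X|},\qquad \|\Phi\|_\gamma=\sum_{X\ni0}|X|(1+\operatorname{diam}X)^\gamma\|\Phi(X)\|.$$
Let $\mathcal B_\gamma$ be the Banach space with this norm, as in [JPS1, JPS2]. Let $\mathcal B_\infty=\bigcap_\gamma\mathcal B_\gamma$ be the Fréchet space of rapidly decaying interactions. Finite-range interactions are dense in each of these spaces. For $\gamma>d$, each $\Phi\in\mathcal B_\gamma$ generates a dynamics $\alpha_\Phi^t$, and the local observables are a core for its generator $\mathfrak d_\Phi$ [JPS2, §2].

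For $\beta\in\mathbb R$, let $\mathrm{Eq}_\beta(\Phi)$ be the set of maximizers of $s(\nu)-\beta\nu(E_\Phi)$ on $\mathcal S$. These are exactly the translation-invariant $(\alpha_\Phi,\beta)$-KMS states ([AM], [JPS2, §2]). Let $\mathrm{Eq}_{\pm\infty}(\Phi)$ be the set of minimizers of $\pm\nu(E_\Phi)$. A state is *thermal* if it lies in $\mathrm{Eq}_\beta(\Phi)$ for some $\beta\in[-\infty,\infty]$. Define

- $\mathrm{Mix}(\Phi)$, the set of barycentres of probability measures on the thermal states;
- $\mathrm{Inv}(\Phi)$, the set of $\alpha_\Phi$-invariant states in $\mathcal S$.

A *steady state* of $\omega\in\mathcal S$ is a limit point of $T^{-1}\int_0^T\omega\circ\alpha_\Phi^t\,dt$ as $T\to\infty$.

### 1.2 Results

**Theorem 1.** *Let $d\ge1$, $q\ge2$ and $d<\gamma\le\infty$. The set of $\Phi\in\mathcal B_\gamma$ such that*
$$\mathrm{Inv}(\Phi)=\mathrm{Mix}(\Phi)\tag{1.1}$$
*is a dense $G_\delta$ in $\mathcal B_\gamma$.*

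**Corollary 2.** *Let $\Phi\in\mathcal B_\gamma$ satisfy (1.1).*

*(a) (Approach to equilibrium.) Every steady state of every $\omega\in\mathcal S$ is a mixture of thermal states, and is thermal if it is ergodic. Moreover,*
$$\lim_{T\to\infty}\ \sup_{\omega\in\mathcal S}\ \frac1T\int_0^T\operatorname{dist}\big(\omega\circ\alpha_\Phi^t,\mathrm{Mix}(\Phi)\big)\,dt=0.$$

*(b) (All eigenstates.) Let $\Lambda_n\uparrow\mathbb Z^d$ be cubes and let $\psi_n$ be arbitrary unit eigenvectors of $H_{\Lambda_n}(\Phi)$. Every limit point of the functionals $O\mapsto|\Lambda_n|^{-1}\langle\psi_n,O_{\Lambda_n}\psi_n\rangle$ lies in $\mathrm{Mix}(\Phi)$.*

*(c) (Irreversibility.) Suppose that $\gamma>2d$ and that $\alpha_\Phi$ is nontrivial, and let $\Psi\in\mathcal B_\gamma$. Either $\alpha_\Psi^t=\alpha_\Phi^{\beta t}$ for some $\beta\in\mathbb R$ and all $t$, or $\omega_+(E_\Psi)>\omega(E_\Psi)$ for every $\omega\in\mathrm{Eq}_1(\Psi)$ and every steady state $\omega_+$ of $\omega$. In particular, up to multiples and physical equivalence, the energy is the only constant of motion in $\mathcal B_\gamma$.*

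Theorem 1 is an analogue, for infinite quantum systems, of the Oxtoby–Ulam theorem on generic ergodicity [OU].

**What is not proved.** The theorem gives no explicit or finite-range interaction satisfying (1.1). It does not cover exponentially weighted spaces such as those of [JPT]. Mixtures cannot be omitted from (1.1), since they are stationary. One expects that a clustering initial state produces a single temperature. We do not prove this: it would require excluding the growth of temperature differences on ever larger scales.

### 1.3 Previous work

To our knowledge, no nontrivial interaction satisfying (1.1) was known.

- The sequel [JPS1] to [JPT] deduces thermalization from two hypotheses: that steady states are Gibbsian for a local interaction, and that the constants of motion are known. The strict inequality in (c) was proved in [JPT] under a regularity hypothesis. That hypothesis is now known to fail in general [We], as is weak Gibbsianity [Pe].
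- Unconditional long-time results for global quenches in infinite volume concern solvable models, such as Ising and free fermion dynamics [Ra, LaR].
- A stationary state is known to be KMS under additional assumptions, such as stability with asymptotic abelianness [HKT] or complete passivity [PW].
- A version of (1.1) is the unproved "Boltzmann hypothesis" in Nachtergaele and Yau's derivation of the Euler equations [NY]. Classical counterparts have been proved after adding noise to the dynamics [OVY, FFL].
- In finite volume there are theorems for most eigenstates [Mo], for restricted or typical initial states [MAMW, PC], for nonlocal random Hamiltonians or perturbations [SHRE, RSTTV], and for special Floquet circuits [Ts]. Certain chains are known to have no nontrivial finite-range conserved quantity [Sh].

### 1.4 Outline

We start from a finite-range interaction and a non-thermal state, and add two small Gaussian terms. Each term is sampled once and then translated to every site.

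The first term, $V$, maps a block of side of order $L$ that resembles the given state into states of larger entropy. Section 3 shows that the golden-rule count of such transitions per site stays bounded, far beyond the kinetic time. In a stationary state the transition rate must therefore nearly vanish.

The rate could also vanish by destructive interference, if a newly created block reappeared intact at a later time. The second term, $W$, prevents this (Section 4). We conclude in Section 6 that such blocks are rare in every stationary state. Baire's theorem does the rest.

Two ideas are borrowed. The positive commutator in Section 4 is in the spirit of Kato–Putnam theory [Ka] and of Voiculescu's dual systems [Vo]. Treating the random parameters as a Fock-space record, and using high moments to handle states that depend on them, is inspired by quantum query complexity [Zh, CGLQ].

## 2. Reduction to one perturbation statement

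### 2.1 Standard tools

Put $k(x,y)=\sum_{Z\ni x,y}\|\Phi(Z)\|$. This kernel has row sums $\|\Phi\|_0$. Let $\alpha_{\Phi,\Lambda}$ be the dynamics in a finite or infinite volume $\Lambda$. For $O\in\mathfrak A_X$ and $O'\in\mathfrak A_Y$, the Lieb–Robinson iteration [LR, NSY] gives
$$\|[\alpha^t_{\Phi,\Lambda}(O),O']\|\le2\|O\|\|O'\|\sum_{x\in X,\,y\in Y}(e^{2|t|k})(x,y).$$
Duhamel's formula then yields
$$\|\alpha^t_\Phi(O)-\alpha^t_\Psi(O)\|\le2|t||X|\|O\|e^{2|t|\|\Phi\|_0}\|\Phi-\Psi\|_0.\tag{2.1}$$
If $\Phi$ has range at most $r_0$, $X\subset\Lambda$, and $X^R$ is the $R$-neighbourhood of $X$, it also yields
$$\|\alpha^t_{\Phi,\Lambda}(O)-\alpha^t_{\Phi,\Lambda\cap X^R}(O)\|\le3|X|\|O\|e^{8|t|\|\Phi\|_0-R/r_0}.\tag{2.2}$$
The same bounds hold for matrices with entries in $\mathfrak A_X$.

The set $\mathcal S$ is a metrizable Choquet simplex. We write $m_\omega$ for the ergodic decomposition of $\omega$. If $\omega$ lies in a closed face, then $m_\omega$ is carried by that face. If $\omega=\int\nu\,dm(\nu)$, then $m_\omega=\int m_\nu\,dm(\nu)$. Each $\mathrm{Eq}_\beta(\Phi)$ is a closed face, so
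$$\omega\in\mathrm{Mix}(\Phi)\iff m_\omega\text{-almost every state is thermal}.\tag{2.3}$$

For a density matrix $\rho$ on a cube $Q$ of side $L$, let $\hat\rho\in\mathcal S$ be the translation average of the periodic product of copies of $\rho$. Then $s(\hat\rho)=S(\rho)/|Q|$. For fixed local $O$, the numbers $\hat\rho(O)$ and $\operatorname{tr}(\rho\,O_Q)/|Q|$ differ by at most $C/L$.

### 2.2 Tests for non-thermal behaviour

Fix a finite $\gamma>d$ and put $M=200d(\lceil\gamma\rceil+d)$. Let $A$ be a self-adjoint local observable and let $N,L$ be positive integers. Divide the block $B=[0,NL)^d\cap\mathbb Z^d$ into $N^d$ cubes $c$ of side $L$, called *tiles*. With $f(x)=\min(\max(x,0),1)$, set
$$K=K_{A,N,L}=\prod_c f(A_c/L^d).$$
Spatial averages have vanishing variance in ergodic states. Hence, for $\omega\in\mathcal S$,
$$\lim_{L\to\infty}\omega(K_{A,N,L}^2)=\int f(\nu(A))^{2N^d}\,dm_\omega(\nu).\tag{2.4}$$

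Call $(A,N)$ *admissible for $\Phi$* if there are numbers $s_1,u\in\mathbb R$ and $\delta>0$, cubes $Q,Q'$, and density matrices $\rho_\pm$ on $\mathcal H_Q$ with the following properties. Here $h=|Q'|^{-1}\sum_{x\in Q'}\tau_x(E_\Phi)$.

- **(A1)** Every $\nu\in\mathcal S$ with $\nu(A)\ge0$ satisfies $s(\nu)<s_1$ and $\nu((h-u)^2)<\delta^2$.
- **(A2)** $\|\rho_\pm\|\le e^{-s_1|Q|}$, $\ \hat\rho_-(E_\Phi)<u-5\delta$, and $\hat\rho_+(E_\Phi)>u+5\delta$.
- **(A3)** $N>6M+1$ and $2\|E_\Phi\|\,((6M+1)/N)^d<\delta$.

The set $\mathcal O(A,N)$ of interactions for which $(A,N)$ is admissible is open. Fix a countable norm-dense set $\mathcal A$ of self-adjoint local observables.

**Lemma 3.** *If $\nu$ is ergodic and not thermal for $\Phi$, there is an admissible pair $(A,N)$ with $A\in\mathcal A$ and $\nu(A)>0$.*

*Proof.* The energy $u=\nu(E_\Phi)$ is neither minimal nor maximal. The maximal entropy at given energy is a concave function, so it has a supporting line at $u$. If $\nu$ attained this maximum, it would be thermal. So some state of energy $u$ has larger entropy than $\nu$. Mix that state with a small amount of a state of higher or lower energy. This gives $\nu_\pm\in\mathcal S$, $s_1$ and $\delta>0$ with
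$$s(\nu_\pm)>s_1>s(\nu),\qquad\pm(\nu_\pm(E_\Phi)-u)>5\delta.$$

Choose a cube $Q_1$ so large that the periodized restrictions of $\nu_\pm$ to $Q_1$ satisfy the same energy inequalities. By subadditivity these restrictions have entropy greater than $s_1|Q_1|$. Take their tensor powers on a large cube $Q$, delete all eigenvalues above $\frac12e^{-s_1|Q|}$, and normalize. By the law of large numbers the deleted weight tends to zero. For large $Q$ we obtain $\rho_\pm$ satisfying (A2).

By ergodicity, $\nu((h-u)^2)<\delta^2$ for large $Q'$. The two inequalities in (A1) thus define an open neighbourhood of $\nu$. By Choquet's lemma, the open slices containing an extreme point of a compact convex set form a neighbourhood base at that point. Slightly shrinking and perturbing such a slice gives $A\in\mathcal A$ with $\nu(A)>0$ and (A1). Finally, take $N$ large. ∎

The main work is the following statement.

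**Proposition 4.** *Let $\Phi$ have finite range and let $(A,N)$ be admissible for $\Phi$. Along a sequence $L\to\infty$ there are finite-range interactions $\Phi_L$ such that*
$$\|\Phi_L-\Phi\|_\gamma\to0,\qquad\sup_{\omega\in\mathrm{Inv}(\Phi_L)}\omega(K_{A,N,L}^2)\to0.$$

### 2.3 Proof of Theorem 1, given Proposition 4

*The inclusion $\mathrm{Mix}\subset\mathrm{Inv}$.* KMS states are stationary. Suppose $\nu$ has extremal energy. Apply to $\nu$ the dynamics generated by the translates of a self-adjoint local $O$, and differentiate the energy at time zero. This gives $\nu(\mathfrak d_\Phi(O))=0$, so $\nu$ is stationary.

*The $G_\delta$ property.* By (2.1), the graph of $\mathrm{Inv}$ is closed in $\mathcal B_\gamma\times\mathcal S$. Thermal states are the maximizers of $\cos\vartheta\,s(\nu)-\sin\vartheta\,\nu(E_\Phi)$ for $|\vartheta|\le\pi/2$. By upper semicontinuity of $s$, their graph is closed. By compactness of the probability measures on $\mathcal S$, so is the graph of $\mathrm{Mix}$. The difference of the two graphs is an $F_\sigma$, and so is its projection along the compact factor $\mathcal S$. Thus (1.1) defines a $G_\delta$.

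*Density for finite $\gamma$.* Let $\mathcal O_n(A,N)$ be the set of $\Phi$ for which some $L\ge n$ satisfies $\omega(K_{A,N,L}^2)<1/n$ for all $\omega\in\mathrm{Inv}(\Phi)$. This set is open because $\mathrm{Inv}$ has closed graph. By Proposition 4, $\mathcal O(A,N)\setminus\mathcal O_n(A,N)$ is nowhere dense.

Take $\Phi$ outside the union of these sets over $A\in\mathcal A$, $N$ and $n$, and let $\omega\in\mathrm{Inv}(\Phi)$. For each admissible pair with $A\in\mathcal A$, (2.4) gives $m_\omega\{\nu:\nu(A)>0\}=0$. By Lemma 3 and (2.3), $\omega\in\mathrm{Mix}(\Phi)$. Baire's theorem gives density.

*The case $\gamma=\infty$.* Write the set (1.1) in $\mathcal B_{d+1}$ as $\bigcap_n\mathcal V_n$ with $\mathcal V_n$ open. Each $\mathcal V_n\cap\mathcal B_\gamma$ is open and dense in $\mathcal B_\gamma$ for every finite $\gamma\ge d+1$. So the finite-range elements of $\mathcal V_n$ are dense in every such $\mathcal B_\gamma$. Hence $\mathcal V_n\cap\mathcal B_\infty$ is open and dense in $\mathcal B_\infty$, and Baire's theorem applies again. ∎

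## 3. An H-theorem

Consider finitely many independent standard Gaussian variables, either real ($w_k$) or complex ($v_k$). Let $\partial_k$ be $\partial/\partial w_k$ in the first case and the holomorphic derivative $\partial/\partial v_k$ in the second. On the Gaussian $L^2$ space these are annihilation operators [Ja]. The number operator $\mathcal N=\sum_k\partial_k^*\partial_k$ has spectrum $\{0,1,2,\dots\}$, and
$$\sum_{k_1,\dots,k_m}\mathbb E\|\partial_{k_1}\cdots\partial_{k_m}\psi\|_{\rm HS}^2=\langle\psi,\mathcal N(\mathcal N-1)\cdots(\mathcal N-m+1)\psi\rangle\tag{3.1}$$
for bounded smooth matrix-valued $\psi$ with bounded derivatives.

Given operators $J_k$ on $\mathbb C^n$, put
$$b_{\rm c}=\Big\|\sum_kJ_k^*J_k\Big\|^{1/2},\qquad b_{\rm r}=\Big\|\sum_kJ_kJ_k^*\Big\|^{1/2}.$$
A *word of duration $T'$* is an $n\times n$ matrix function which is a product of constant contractions and propagators $e^{-it_iH_i}\otimes1$. The factors may act between spaces $\mathbb C^n\otimes\mathbb C^l$ with different $l$. We require $\sum|t_i|\le T'$, and that each $H_i$ be self-adjoint and real-affine in the Gaussian variables, with $\partial_kH_i=J_k$.

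**Lemma 5.** *A word $\psi$ of duration $T'$ satisfies, pointwise,*
$$\sum_{k_1,\dots,k_m}\|\partial_{k_1}\cdots\partial_{k_m}\psi\|_{\rm HS}^2\le n\,(b_{\rm r}T')^{2m}.$$

*Proof.* By Duhamel's formula, the derivative is an integral over $m$ insertion times, of total measure at most $T'^m$. Up to a phase, the integrand $\psi_{k_1\dots k_m}$ is the word with $J_{k_1},\dots,J_{k_m}$ inserted at those times. A backward propagator also inserts $J_k$, not $J_k^*$.

For $X\ge0$ we have $\|\sum_k(J_k\otimes1)X(J_k\otimes1)^*\|\le b_{\rm r}^2\|X\|$. Applying this $m$ times gives $\sum\psi_{k_1\dots k_m}\psi_{k_1\dots k_m}^*\le b_{\rm r}^{2m}$. Take the trace and use Minkowski's inequality. ∎

The case $b_{\rm r}\ll b_{\rm c}$ describes transitions that increase the entropy by a large amount.

**Proposition 6.** *Let $H_0$ be self-adjoint on $\mathbb C^n$, $n\ge2$, and put $p=\lceil\log n\rceil$. Let*
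$$H=H_0+\sum_k(v_kJ_k+\bar v_kJ_k^*),\qquad U_t=e^{-itH},\qquad X_k=\int_0^TU_t^*J_kU_t\,dt,\qquad Y=\sum_kX_k^*X_k.$$
*If $5p\,b_{\rm r}b_{\rm c}^2T^3\le1$, then $\mathbb E\|Y\|\le16p$.*

*Proof.* Let $\mathbf J=\sum_kJ_k\otimes|k\rangle$, which has norm $b_{\rm c}$. Then
$$Y=\int_0^T\!\!\int_0^TU_t^*\,\mathbf J^*(U_{t-s}\otimes1)\,\mathbf J\,U_s\,ds\,dt.$$
So both $Y^p$ and $U_TY^p$ equal $(b_{\rm c}T)^{2p}$ times an average of words of duration $3pT$. By Lemma 5, for either function the left side of (3.1) with $m=p$ is at most
$$e^p(b_{\rm c}T)^{4p}(3p\,b_{\rm r}T)^{2p}\le1.$$
Since $\mathcal N\le p+\mathcal N(\mathcal N-1)\cdots(\mathcal N-p+1)$, both functions $\psi$ satisfy
$$\sum_k\mathbb E\|\partial_k\psi\|_{\rm HS}^2\le p\,\mathbb E\operatorname{tr}Y^{2p}+1.$$
Now $\partial_k(U_TY^p)-U_T\partial_k(Y^p)=-iU_TX_kY^p$. Squaring and summing over $k$ gives
$$\mathbb E\operatorname{tr}Y^{2p+1}\le4p\,\mathbb E\operatorname{tr}Y^{2p}+4.$$
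For $a,y\ge0$ we have
$$ay^{2p}\le\tfrac12y^{2p+1}+\tfrac12(2a)^{2p+1}.\tag{3.2}$$
Therefore $\mathbb E\operatorname{tr}Y^{2p+1}\le n(8p)^{2p+1}+8\le(16p)^{2p+1}$. ∎

## 4. Absence of revivals

From now on $\Phi$ is a fixed finite-range interaction and $L\to\infty$. Positive constants $C,\eta$ do not depend on $L$ and may change from line to line. A quantity is *polynomial* if it is at most $L^C$, and *negligible* if it is $O(L^{-k})$ for every $k$. Set
$$\ell=\lceil(\log L)^2\rceil,\qquad D=q^{\ell^d},\qquad\lambda=\ell^{-\gamma-2d-1},\qquad t_0=L^{-0.45d}.$$
Note that $1/D$ is negligible.

Let $(\sqrt D\,\Gamma_k)_k$ be a Hilbert–Schmidt orthonormal basis of the self-adjoint operators on the cube $[0,\ell)^d$. Then $\sum\Gamma_k^2=1$, and $\sum\Gamma_k\otimes\bar\Gamma_k$ is the projection onto the standard maximally entangled vector. Let $W=\sum w_k\Gamma_k$. This is a GUE matrix, and $\mathbb P(\|W\|>3)\le e^{-\eta D}$ for large $D$ [HT].

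Give each site $x$ under consideration a *reference* copy of $\mathbb C^q$, on which no Hamiltonian acts. Let $\Pi_S^y$ be the projection requiring, for every $x\in S$, that the reference of $x$ and the physical site $x+y$ be in the standard maximally entangled state. Put $\Pi_S=\Pi_S^0$.

Let $\mathcal T_S$ be the normalized partial trace over $S$. For a physical operator $X$ we have $\Pi_SX\Pi_S=\mathcal T_S(X)\Pi_S$, and hence
$$\|X\Pi_S\|^2=\|\mathcal T_S(X^*X)\|.\tag{4.1}$$
Likewise, compression by $\Pi_S^y$ replaces an operator on the references of $S$ by its normalized trace. Also,
$$\|\Pi_S^y\Pi_S\|=q^{-|S|}\qquad(y\ne0).\tag{4.2}$$
To see this, let $\iota_y$ be the isometry inserting the entangled pairs, so that $\iota_y\iota_y^*=\Pi^y_S$. Translation by $y$ has no cycles. Therefore $q^{|S|}\iota_y^*\iota_0$ maps the product basis bijectively onto the product basis.

**Proposition 7.** *Let $\Lambda$ have polynomial volume and contain a cube $S$ of side $L$ and its translate $S+y$. Let*
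$$H^0=H_\Lambda(\Phi)+\lambda\sum_z\tau_z(W),$$
*where the sum is over the translates supported in $\Lambda$. Let $H=H^0+H_1$, with $H_1$ any nonrandom self-adjoint operator on $\mathcal H_\Lambda$. Put*
$$\mathcal U_t=e^{-itH^0}\quad(0\le t\le t_0),\qquad\mathcal U_t=e^{-i(t-t_0)H}e^{-it_0H^0}\quad(t\ge t_0).$$
*Suppose $t$ is polynomial, and $y\ne0$ or $t\ge t_0$. Then $\mathbb E\|\Pi_S^y\,\mathcal U_t\Pi_S\|$ is negligible, uniformly in $H_1$, $S$, $y$ and $t$.*

*Proof.* Choose $r=\lfloor L/\ell\rfloor^d$ disjoint cubes $S_1,\dots,S_r\subset S$ of side $\ell$. Let $\Xi=\sum_i(1-\Pi_{S_i})$ count the cubes that are no longer paired with their references.

**Step 1: short times.** Suppose $\|W\|\le3$. Each term of $H^0$ meets at most $C$ of the $S_i$, and the terms meeting $S$ have total norm at most $CL^d$. So $\|e^\Xi H^0e^{-\Xi}-H^0\|\le CL^d$, and
$$\|e^\Xi\,\mathcal U_s\Pi_S\|\le e^{Ct_0L^d}=e^{o(r)}\qquad(s\le t_0).\tag{4.3}$$
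Thus $\|1_{\{\Xi>r/2\}}\mathcal U_s\Pi_S\|$ is negligible.

The projection $1_{\{\Xi\le r/2\}}$ is bounded by the sum of the $\Pi_{S'}$ over unions $S'$ of at least $r/2$ of the cubes. For $y\ne0$, (4.2) gives $\|\Pi_S^y1_{\{\Xi\le r/2\}}\|^2\le2^rq^{-r\ell^d}$. This proves the proposition for $t<t_0$. Assume from now on that $t\ge t_0$.

**Step 2: a positive commutator.** Let $n$ be the dimension of $\mathcal H_\Lambda$ together with the references of $S$, and let $p=\lceil\log n\rceil$. Put
$$\Upsilon=\Pi_S^y\,\mathcal U_t\Pi_S,\qquad\psi=(\Upsilon^*\Upsilon)^p,\qquad\psi_s=\mathcal U_s\psi\quad(0\le s\le t).$$
We regard $\psi$ and $\psi_s$ as vectors in the Gaussian $L^2$ space of Hilbert–Schmidt-valued functions of $w$. Matrices act on this space by left multiplication.

The momenta $\pi_k=i(\partial_k^*-\partial_k)=i^{\mathcal N}w_k\,i^{-\mathcal N}$ commute with each other, and $[w_k,\pi_l]=2i\delta_{kl}$. Let $Z=\sum_k\pi_k\bar\Gamma_k$, a $D\times D$ matrix function of $\pi$. Let $Z_i$ be this matrix acting on the references of $S_i$. The $Z_i$ commute with each other and with every nonrandom physical operator. Therefore
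$$i[H,Z_i]=i[H^0,Z_i]=-2\lambda\sum_{z:\,S_i+z\subset\Lambda}\Pi_{S_i}^z\ \le\ -2\lambda\Pi_{S_i}.\tag{4.4}$$
All the projections in (4.4) commute with $Z_j$ for $j\ne i$. Define
$$\theta=\lambda t_0/80,\qquad G=\prod_{i=1}^r(1+\theta Z_i).$$

**Step 3: a cutoff.** Let $\chi$ be the spectral projection of $\pi$ on the set where $\|Z\|\le3$ and $|\operatorname{tr}Z|\le\theta D$. Write $\mathfrak e$ for any error of size at most $\exp(-\eta D+L^C)$. We claim that
$$\|(1-\chi)(1+\|Z\|)^r\psi_s\|=\mathfrak e.\tag{4.5}$$

Conjugation by $i^{\mathcal N}$ turns $Z$ into $\bar W$. Since $\operatorname{tr}W$ is a standard Gaussian, the excluded event has probability at most $e^{-\eta D}$. Bounding $\|W\|$ by $\|W\|_{\rm HS}$ gives $\mathbb E(1+\|W\|)^{8r}\le\exp(L^C)$.

The function $\psi_s$ is a word of polynomial duration $T'$, with $b_{\rm r}\le\lambda|\Lambda|$. Nelson's hypercontractive inequality [Ja] says that $3^{-\mathcal N/2}$ is a contraction from $L^2$ to $L^4$. This operator has a positive kernel, so the inequality also holds for vector-valued functions. Using $3^{\mathcal N}=\sum_m2^m\binom{\mathcal N}m$, (3.1) and Lemma 5, we get
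$$\|i^{-\mathcal N}\psi_s\|_{L^4}^2\le\langle\psi_s,3^{\mathcal N}\psi_s\rangle\le n\,e^{2b_{\rm r}^2T'^2}\le\exp(L^C).$$
Hölder's inequality now gives (4.5).

**Step 4: decay of $G$.** On the range of $\chi$ all factors of $G$ are positive. Put $\phi_s=G^{1/2}\chi\psi_s$ and $\mathcal G(s)=\langle\psi_s,G\psi_s\rangle=\|\phi_s\|^2+\mathfrak e$. Since $\psi=\Pi_S\psi$ and $\Pi_SG\Pi_S=(1+\theta\operatorname{tr}Z/D)^r\Pi_S$,
$$\mathcal G(0)\le e^{\theta^2r}\|\psi\|^2+\mathfrak e.$$
The operator $G$ is a differential operator with polynomial coefficients, so we may differentiate $\mathcal G$ for $s\ne t_0$. By (4.4) and (4.5),
$$\mathcal G'(s)\le-2\theta\lambda\sum_i\|\Pi_{S_i}(1+\theta Z_i)^{-1/2}\phi_s\|^2+\mathfrak e.\tag{4.6}$$
In particular, $\mathcal G(t)\le\mathcal G(t_0)+\mathfrak e$.

Now let $s<t_0$. Since $\theta\to0$, the sum in (4.6) is at least
$$\langle\phi_s,(r-\Xi)\phi_s\rangle-C\theta r\|\phi_s\|^2\ \ge\ \frac r4\|\phi_s\|^2-\frac r2\,e^{-r}\|e^\Xi\phi_s\|^2.$$
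Conjugating factor by factor gives $\|e^\Xi G^{1/2}\chi e^{-\Xi}\|\le(1+C\theta)^r=e^{o(r)}$. Together with (4.3), this yields $e^{-r}\|e^\Xi\phi_s\|^2\le e^{-r/2}\|\psi\|^2+\mathfrak e$. The event $\|W\|>3$ contributes only to $\mathfrak e$. Thus
$$\mathcal G'(s)\le-\tfrac12\theta\lambda r\big(\mathcal G(s)-2e^{-r/2}\|\psi\|^2\big)+\mathfrak e\qquad(s<t_0).$$
As $\frac12\theta\lambda rt_0=40\theta^2r$, we obtain
$$\|\phi_t\|^2\le2e^{-39\theta^2r}\|\psi\|^2+\mathfrak e.\tag{4.7}$$

**Step 5: conclusion.** We have $(1+x)^{-1}\le1-x+2x^2$ for $|x|\le\frac12$. So, on the range of $\chi$,
$$\Pi_S^yG^{-1}\Pi_S^y=\big(D^{-1}\operatorname{tr}(1+\theta Z)^{-1}\big)^r\,\Pi_S^y\le e^{19\theta^2r}.$$
Put $\varepsilon=2e^{-20\theta^2r}$. By (4.5) and (4.7), $\|\Pi_S^y\psi_t\|^2\le\varepsilon\|\psi\|^2+\mathfrak e$. In other words,
$$\mathbb E\operatorname{tr}(\Upsilon^*\Upsilon)^{2p+1}\le\varepsilon\,\mathbb E\operatorname{tr}(\Upsilon^*\Upsilon)^{2p}+\mathfrak e.$$
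By (3.2), the left side is at most $n(2\varepsilon)^{2p+1}+\mathfrak e$. Hence
$$\mathbb E\|\Upsilon\|^2\le C\varepsilon+|\mathfrak e|^{1/(2p+1)}.$$
The first term is negligible because $\theta^2r\ge L^{0.1d}/(\log L)^C$. The second is negligible because $p$ is polynomial and $D$ exceeds every power of $L$. ∎

## 5. The perturbation

We now begin the proof of Proposition 4. Fix the data in (A1)–(A3), and let $L$ run through the large multiples of the side of $Q$. Write $H_B=H_B(\Phi)$ and $H_c=H_c(\Phi)$. Let $P_c$ be the support projection of $f(A_c/L^d)$, and let $P=\prod_cP_c$.

**Lemma 8.** *There is $s_0<s_1$ such that, for large $L$,*
$$\operatorname{rank}_{\mathcal H_c}P_c\le e^{s_0L^d},\qquad\|(H_B-u|B|)P\|\le\delta|B|,\qquad\|[H_B,K]\|=o(|B|).$$

*Proof.* If $\rho_L$ are density matrices on $\mathcal H_c$ supported in $P_c$, every limit point $\nu$ of $\hat\rho_L$ has $\nu(A)\ge0$. Take $\rho_L$ proportional to $P_c$. The first claim follows from (A1) and upper semicontinuity.

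Next let $O=h-u$. Then $\|O_c-(H_c-uL^d)\|\le CL^{d-1}$, and $(O_c)^2\le L^d(O^2)_c$. Taking $\rho_L$ to be arbitrary pure states, (A1) gives
$$\limsup_L L^{-d}\|(H_c-uL^d)P_c\|<\delta.$$
Summing over tiles proves the second claim.

Finally, $\|[H_B,A_c/L^d]\|\le C$. Uniform polynomial approximation of $f$ proves the third claim. ∎

### 5.1 Definition

Inside $B$ consider the nested cubes
$$F_i=[3iL,(6M+1-3i)L)^d\qquad(0\le i\le M),\qquad F=F_0.$$
The innermost cube $F_M$ has side $L$. Divide $B\setminus F$ into $j_*\le CL^d$ translates of $Q$, called *cells*.

For $0\le j\le j_*$, let $\sigma_j$ be the product density matrix on $B$ which is maximally mixed on $F$, equal to $\rho_+$ on the first $j$ cells, and equal to $\rho_-$ on the others. By (A2), $s_1\le\log q$ and $\|\sigma_j\|\le e^{-s_1|B|}$.

With $a,a'$ ranging over the product basis of $\mathcal H_B$, put $E_{jaa'}=\sigma_j^{1/2}|a\rangle\langle a'|K$. By Lemma 8,
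$$\sum_{a,a'}E_{jaa'}^*E_{jaa'}=K^2\le1,\qquad\sum_{a,a'}E_{jaa'}E_{jaa'}^*=\sigma_j\operatorname{tr}K^2\le e^{-(s_1-s_0)|B|}.\tag{5.1}$$

We also use the column $\mathbf E_j=\sum_{a,a'}E_{jaa'}\otimes|a\rangle\otimes|a'\rangle$. It equals $\mathbf I_jK$, where $\mathbf I_j$ is the isometry
$$\zeta\mapsto\Big(\sum_a\sigma_j^{1/2}|a\rangle\otimes|a\rangle\Big)\otimes\zeta.$$
Regard the middle tensor factor as the references of $B$. Let $\mathbf E_j^x$ be the column with all entries translated by $x$. Since $\sigma_j$ is maximally mixed on $F$,
$$\mathbf E_j^x=\Pi_F^x\,\mathbf E_j^x.\tag{5.2}$$

Take standard complex Gaussians $v_{jaa'}$, independent of each other and of $W$, and set
$$V_+=\sum_{j,a,a'}v_{jaa'}E_{jaa'},\qquad V=V_++V_+^*,\qquad g=L^{-\gamma-20d}.$$
**The interaction $\Phi_L$ is $\Phi$ plus all translates of $\lambda W$ and of $gV$.** If $\|W\|\le3$ and $\|V\|\le L^{2d}$, then
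$$\|\Phi_L-\Phi\|_\gamma\le3/\ell+CL^{-16d}\to0.\tag{5.3}$$

Put $T=g^{-2}L^{3d}$, and let $\Lambda$ be a cube centred at $0$ with side between $TL^3$ and $2TL^3$. Our choice of $M$ ensures that
$$L^{d+2}\,T^2|\Lambda|^2=o(L^M).\tag{5.4}$$
Let $\Lambda^\circ=\{x:B+x\subset\Lambda\}$. With $H^0$ as in Proposition 7, put
$$H=H_\Lambda(\Phi_L)=H^0+g\sum_{z\in\Lambda^\circ}\tau_z(V),\qquad U_t=e^{-itH}.$$

### 5.2 The outer layers of $F$ shield its centre

In Proposition 7 the term $H_1$ is switched off until time $t_0$. The next two lemmas show that, for our choice of $H_1$, this makes little difference.

**Lemma 9.** *With probability tending to one, $\|V\|\le L^{2d}$, and $\|\mathcal T_c(V^2)\|\le e^{-\eta L^d}$ for every tile $c$.*

*Proof.* We use the matrix Gaussian inequality [Tr, Theorem 4.1.1]: for $n\times n$ matrices $X_k$,
$$\mathbb E\Big\|\sum v_kX_k\Big\|\le C\sqrt{\log 2n}\ \max\Big(\Big\|\sum X_k^*X_k\Big\|,\Big\|\sum X_kX_k^*\Big\|\Big)^{1/2}.$$
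With (5.1) it gives $\mathbb E\|V_+\|\le CL^d$.

By (4.1), it remains to bound $\|V\Pi_c\|$, with a new set of references for $c$. We have $V_+=V_+P_c$ and
$$\|P_c\Pi_c\|^2=q^{-L^d}\operatorname{rank}P_c\le e^{-(s_1-s_0)L^d}.$$
This controls $V_+\Pi_c$. For $V_+^*\Pi_c$, apply the inequality to $X_{jaa'}=E_{jaa'}^*\Pi_c$. The sum $\sum X^*X$ is exponentially small by (5.1). The other sum is
$$\sum XX^*=\sum_jK^2\otimes q^{-L^d}\sigma_{j,c}^{\mathsf T},$$
where $\sigma_{j,c}$ is the marginal of $\sigma_j$ on $c$. It is also exponentially small. Markov's inequality finishes the proof. ∎

**Lemma 10.** *Suppose that $\|W\|\le3$ and that the conclusions of Lemma 9 hold. For $x\in\Lambda^\circ$ and $0\le t\le1$,*
$$\|(1-\Pi_{F_M}^x)\,e^{itH^0}U_t\,\Pi_F^x\|\le CL^{-M}.$$

*Proof.* Translate coordinates so that $x=0$. Write $\Pi_i=\Pi_{F_i}$, so that $\Pi_0\le\dots\le\Pi_M$. For $0\le s\le1$, write $X(s)=e^{isH^0}Xe^{-isH^0}$. The interaction in $H^0$ has range at most $\ell$. By (2.2), this evolution enlarges supports by at most $L$, up to negligible errors.

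Put $V_z=\tau_z(V)$. We claim that $(1-\Pi_i)V_z(s)\Pi_{i-1}$ is negligible for all $z\in\Lambda^\circ$ and $1\le i\le M$.

If $\operatorname{dist}(B+z,F_i)>L$, then $V_z(s)$ commutes with $\Pi_i$ up to a negligible error, and the claim follows.

Otherwise some tile $c$ of $B+z$ lies within distance $L$ of $F_i$. The $L$-neighbourhood of $c$ is then contained in $F_{i-1}$. So for each unitary $\mathsf u\in\mathfrak A_c$, the operator $\mathsf u(s)$ is negligibly close to a unitary in $\mathfrak A_{F_{i-1}}$. Conjugation by such a unitary does not change the partial trace over $F_{i-1}$. Averaging over $\mathsf u$ gives
$$\mathcal T_{F_{i-1}}\big(V_z^2(s)\big)=\mathcal T_{F_{i-1}}\big((\mathcal T_cV_z^2)(s)\big)+\text{negligible}.$$
By Lemma 9 and (4.1), $V_z(s)\Pi_{i-1}$ is negligible. This proves the claim.

The propagator $\tilde U_s=e^{isH^0}U_s$ has generator $\mathsf V(s)=g\sum_zV_z(s)$. Only $CL^d$ translates of $B$ come within distance $L$ of $F$. Hence
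$$\|(1-\Pi_i)\mathsf V(s)\Pi_i\|\le CgL^{3d}+\text{negligible}\le L^{-1}.$$
The operators $y_i(s)=(1-\Pi_i)\tilde U_s\Pi_0$ vanish at $s=0$ and satisfy
$$iy_i'=(1-\Pi_i)\mathsf V(1-\Pi_i)\,y_i+(1-\Pi_i)\mathsf V\Pi_i\,y_{i-1}+(1-\Pi_i)\mathsf V\Pi_{i-1}\tilde U\Pi_0.$$
The first term generates a unitary evolution, and the last is negligible. Therefore
$$\sup_s\|y_i(s)\|\le L^{-1}\sup_s\|y_{i-1}(s)\|+\text{negligible}.$$
Iterate, starting from $\|y_0\|\le1$. ∎

### 5.3 Choice of a sample

Let $\mathcal U_t$ be as in Proposition 7, with $H_1=g\sum_z\tau_z(V)$. With $t'=\min(t,t_0)$ we have $U_t=\mathcal U_t\,e^{it'H^0}U_{t'}$. On the event of Lemma 10 it follows that
$$\|\Pi_F^yU_t\Pi_F^x\|\le\|\Pi_{F_M}^y\,\mathcal U_t\Pi_{F_M}^x\|+CL^{-M}.$$
Apply Proposition 7 conditionally on $V$, and then use Fubini's theorem, Markov's inequality and (5.4). With probability tending to one,
$$\sum_{x,y\in\Lambda^\circ}\int_0^T1_{\{x\ne y\text{ or }t\ge t_0\}}\,\|\Pi_F^yU_t\Pi_F^x\|\,dt\le L^{-d-2}\,T^{-1}.\tag{5.5}$$

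Next apply Proposition 6 conditionally on $W$, with $J_{jaa'}=g\sum_{x\in\Lambda^\circ}\tau_x(E_{jaa'})$. By (5.1), $b_{\rm r}\le e^{-\eta L^d}$, while $b_{\rm c}$, $T$ and $p$ are polynomial. So the hypothesis holds for large $L$. Write $\mathbf E_j^x(t)=(U_t^*\otimes1)\mathbf E_j^xU_t$. With probability at least $\frac12$,
$$g^2\,\Big\|\sum_j\sum_{x,y\in\Lambda^\circ}\int_0^T\!\!\int_0^T\mathbf E_j^y(t)^*\,\mathbf E_j^x(s)\,ds\,dt\Big\|\le C|\Lambda|.\tag{5.6}$$

For each large $L$, fix a sample with $\|W\|\le3$ and $\|V\|\le L^{2d}$ that satisfies (5.5) and (5.6). The rest of the argument is deterministic.

## 6. End of the proof of Proposition 4

Let $\omega\in\mathrm{Inv}(\Phi_L)$. All estimates below are uniform in $\omega$. We work in the GNS representation of $\omega$, with cyclic vector $\Omega$. Let $\mathcal L$ be the self-adjoint operator with $\mathcal L\Omega=0$ and $\alpha^t_{\Phi_L}(O)=e^{it\mathcal L}Oe^{-it\mathcal L}$. It acts trivially on the auxiliary tensor factors.

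Let $\mu_j$ be the spectral measure of $\mathcal L$ in the vector $\Omega_j=\mathbf E_j\Omega$. It has total mass $\omega(K^2)\le1$, and
$$\hat\mu_j(t):=\int e^{it\xi}\,d\mu_j(\xi)=\omega\big(\mathbf E_j^*\,\alpha^t_{\Phi_L}(\mathbf E_j)\big).$$
Put $\Delta=L^{0.1d}$. We show that, as $j$ increases, almost no mass can cross the interval $[-\Delta,\Delta]$, although most of the mass has to.

**Step 1: there is little mass near zero.** Call $x$ a bulk site if $B+x$ has distance more than $TL^2$ from $\Lambda^c$. At least half the sites of $\Lambda$ are bulk sites, including $0$. The interaction $\Phi_L$ has range at most $NL$. So by (2.2), $\mathbf E_j^x(t)-\alpha^t_{\Phi_L}(\mathbf E_j^x)$ is negligible for bulk $x$ and $|t|\le T$.

By (5.2),
$$\|\mathbf E_j^y(t)^*\mathbf E_j^x(s)\|\le\|\Pi_F^yU_{t-s}\Pi_F^x\|.$$
Hence (5.5) gives
$$\int_{t_0\le|t|\le T}|\hat\mu_j(t)|\,dt\le L^{-3d}.\tag{6.1}$$
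It also shows that the terms with $x\ne y$ contribute $o(1)$ to (5.6).

Each term with $x=y$ in (5.6) is a positive operator. Evaluate in $\omega$ and keep only the bulk terms with a given $j$. Invariance of $\omega$ under space and time translations gives
$$\frac1T\int_0^T\!\!\int_0^T\hat\mu_j(s-t)\,ds\,dt\le\frac C{g^2T}=CL^{-3d}.\tag{6.2}$$

Consider
$$\varphi_j(\xi)=\int_{-T}^T\Big(1-\frac{|t|}T\Big)e^{-it\xi}\hat\mu_j(t)\,dt.$$
This is the convolution of $\mu_j$ with the Fejér kernel, which is nonnegative and has mass at least $1$ in $[-\Delta,\Delta]$. The left side of (6.2) is $\varphi_j(0)$. Use $|1-\cos t\xi|\le t^2\xi^2/2$ for $|t|\le t_0$, and (6.1) for the other times. We obtain
$$\varphi_j(\xi)+\varphi_j(-\xi)\le2\varphi_j(0)+\xi^2t_0^3+4L^{-3d}.$$
Therefore
$$\mu_j([-\Delta,\Delta])\le\int_{-2\Delta}^{2\Delta}\varphi_j(\xi)\,d\xi\le C\big(\Delta L^{-3d}+\Delta^3t_0^3\big)\le CL^{-1.05d}.\tag{6.3}$$

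**Step 2: mass cannot jump over the interval.** The states $\sigma_j$ and $\sigma_{j+1}$ differ on one cell. Hence $\Omega_{j+1}=\mathsf U_j\Omega_j$, where $\mathsf U_j$ is a unitary acting on that cell and its references.

Expand the twelvefold commutator $\operatorname{ad}_{\mathcal L}^{12}(\mathsf U_j)$ in the terms of $\Phi_L$. Contributions not involving $V$ stay in a cube of side $C\ell$, and their norms sum to at most $C\ell^{12d}$. The others stay in a cube of side $CL$, and their norms sum to at most $CgL^{15d}\le C$. Thus
$$\|\operatorname{ad}_{\mathcal L}^{12}(\mathsf U_j)\|\le C\ell^{12d}.$$

Let $1_+$ and $1_-$ be the spectral projections of $\mathcal L$ on $(\Delta,\infty)$ and $(-\infty,-\Delta)$. For $X$ in the domain of $\operatorname{ad}_{\mathcal L}$,
$$1_+X1_-=\int_0^\infty e^{-s\mathcal L}1_+[\mathcal L,X]1_-e^{s\mathcal L}\,ds,$$
so $\|1_+X1_-\|\le(2\Delta)^{-1}\|1_+[\mathcal L,X]1_-\|$. Twelve applications give
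$$\|1_+\mathsf U_j1_-\|\le C\ell^{12d}L^{-1.2d}=o(L^{-d}).$$
Thus $\|1_+\Omega_{j+1}\|\le\|(1-1_-)\Omega_j\|+o(L^{-d})$. Square this inequality, use (6.3), and sum over the $j_*\le CL^d$ values of $j$:
$$\mu_{j_*}((\Delta,\infty))\le\mu_0((\Delta,\infty))+o(1).\tag{6.4}$$

**Step 3: the mass starts on the left and ends on the right.** Let $u_j=\operatorname{tr}(\sigma_jH_B)/|B|$. By (A2) and (A3),
$$\lim_Lu_0<u-4\delta,\qquad\lim_Lu_{j_*}>u+4\delta.$$
The terms of $\Phi_L$ meeting $B$ add up to $H_B$ plus an operator of norm $o(|B|)$. So $\mathcal L\Omega_j=[H_B,\mathbf E_j]\Omega+o(|B|)$. Moreover,
$$[H_B,\mathbf E_j]-(u_j-u)|B|\,\mathbf E_j=(H_B-u_j|B|)\,\mathbf I_jK-\mathbf I_j(H_B-u|B|)K+\mathbf I_j[H_B,K].$$
The first term has norm at most $\operatorname{Var}_{\sigma_j}(H_B)^{1/2}\le C|B|^{1/2}$, because $\sigma_j$ is a product over sets of bounded size. Lemma 8 and $K=PK$ control the other two. Hence
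$$\big\|\big(\mathcal L-(u_j-u)|B|\big)\Omega_j\big\|\le\delta|B|\,\omega(K^2)^{1/2}+o(|B|).$$
Since $\Delta=o(|B|)$, Chebyshev's inequality gives
$$\mu_0((\Delta,\infty))\le\tfrac1{16}\,\omega(K^2)+o(1),\qquad\mu_{j_*}((\Delta,\infty))\ge\tfrac{15}{16}\,\omega(K^2)-o(1).$$

Comparison with (6.4) shows that $\omega(K^2)=o(1)$, uniformly in $\omega\in\mathrm{Inv}(\Phi_L)$. Together with (5.3), this proves Proposition 4, and hence Theorem 1. ∎

## 7. Proof of Corollary 2

(a) Steady states lie in $\mathrm{Inv}(\Phi)$, so the first sentence follows from (1.1) and (2.3).

For the limit, take any $\omega_n\in\mathcal S$ and $T_n\to\infty$. Let $m$ be a limit point of the laws of $\omega_n\circ\alpha_\Phi^t$, with $t$ uniform in $[0,T_n]$. The barycentre of $m$ is stationary, so it lies in $\mathrm{Mix}(\Phi)$. Its ergodic decomposition is $\int m_\nu\,dm(\nu)$. By (2.3), $m$ is carried by $\mathrm{Mix}(\Phi)$. The distance to $\mathrm{Mix}(\Phi)$ is bounded and continuous, so the claim follows.

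(b) A limit point defines a state $\omega\in\mathcal S$. For local $O$ we have $\langle\psi_n,[H_{\Lambda_n}(\Phi),O_{\Lambda_n}]\psi_n\rangle=0$. Dividing by $|\Lambda_n|$ and passing to the limit gives $\omega(\mathfrak d_\Phi(O))=0$. Hence $\omega\in\mathrm{Inv}(\Phi)$.

(c) Suppose that $\omega_+(E_\Psi)\le\omega(E_\Psi)$ for some $\omega\in\mathrm{Eq}_1(\Psi)$ and some steady state $\omega_+$ of $\omega$. For $\gamma>2d$ the specific entropy is conserved at finite times [JPS2, §3.1]. Since $s$ is affine and upper semicontinuous, $s(\omega_+)\ge s(\omega)$. Hence $\omega_+\in\mathrm{Eq}_1(\Psi)$. By (1.1) and (2.3), some ergodic component $\nu$ of $\omega_+$ lies both in $\mathrm{Eq}_1(\Psi)$ and in some $\mathrm{Eq}_\beta(\Phi)$.

The algebra $\mathfrak A$ is simple and the modular group is unique. So a state is KMS at inverse temperature $1$ for at most one dynamics. If $\beta$ is finite, this gives $\alpha_\Psi^t=\alpha_\Phi^{\beta t}$. If $\beta=\pm\infty$, then $\nu$ also lies in $\mathrm{Eq}_1(\Psi\pm\Phi)$. This gives $\alpha_{\Psi\pm\Phi}=\alpha_\Psi$, so $\alpha_\Phi$ is trivial, which was excluded. ∎

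## References

- [AM] H. Araki, H. Moriya, Equilibrium statistical mechanics of fermion lattice systems, *Rev. Math. Phys.* 15 (2003).
- [BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics* 1, 2, Springer.
- [CGLQ] K.-M. Chung, S. Guo, Q. Liu, L. Qian, Tight quantum time-space tradeoffs for function inversion, FOCS 2020.
- [FFL] J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, *Probab. Theory Relat. Fields* 99 (1994).
- [HKT] R. Haag, D. Kastler, E. B. Trych-Pohlmeyer, Stability and equilibrium states, *Commun. Math. Phys.* 38 (1974).
- [HT] U. Haagerup, S. Thorbjørnsen, Random matrices with complex Gaussian entries, *Expo. Math.* 21 (2003).
- [Ja] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
- [JPS1] V. Jakšić, C.-A. Pillet, A. Szczepanek, Approach to equilibrium in translation-invariant quantum systems: structural results II, arXiv:2610.21475.
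- [JPS2] V. Jakšić, C.-A. Pillet, A. Szczepanek, Dynamical conservation laws in quantum spin systems, arXiv:2610.21489.
- [JPT] V. Jakšić, C.-A. Pillet, C. Tauber, Approach to equilibrium in translation-invariant quantum systems: some structural results, *Ann. Henri Poincaré* 25 (2024), arXiv:2204.00440.
- [Ka] T. Kato, Smooth operators and commutators, *Studia Math.* 31 (1968).
- [LaR] O. E. Lanford, D. W. Robinson, Approach to equilibrium of free quantum systems, *Commun. Math. Phys.* 24 (1972).
- [LR] E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, *Commun. Math. Phys.* 28 (1972).
- [MAMW] M. P. Müller, E. Adlam, L. Masanes, N. Wiebe, Thermalization and canonical typicality in translation-invariant quantum lattice systems, arXiv:1312.7420.
- [Mo] T. Mori, Weak eigenstate thermalization with large deviation bound, arXiv:1609.09776.
- [NSY] B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for quantum lattice systems I, *J. Math. Phys.* 60 (2019).
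- [NY] B. Nachtergaele, H.-T. Yau, Derivation of the Euler equations from quantum dynamics, *Commun. Math. Phys.* 243 (2003).
- [OU] J. C. Oxtoby, S. M. Ulam, Measure-preserving homeomorphisms and metrical transitivity, *Ann. of Math.* 42 (1941).
- [OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, *Commun. Math. Phys.* 155 (1993).
- [PC] S. Pilatowsky-Cameo, S. Choi, Quantum thermalization must occur in translation-invariant systems at high temperature, arXiv:2409.07516.
- [Pe] L. Pettinari, A finite-range, translation-invariant counterexample to weak Gibbsianity, arXiv:2610.41871.
- [PW] W. Pusz, S. L. Woronowicz, Passive states and KMS states for general quantum systems, *Commun. Math. Phys.* 58 (1978).
- [Ra] C. Radin, Approach to equilibrium in a simple model, *J. Math. Phys.* 11 (1970).
- [RSTTV] B. Roos, S. Sugimoto, S. Teufel, R. Tumulka, C. Vogel, Macroscopic thermalization for highly degenerate Hamiltonians after slight perturbation, arXiv:2408.15832.
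- [Sh] N. Shiraishi, Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field, *EPL* 128 (2019).
- [SHRE] S. Sugimoto, J. Henheik, V. Riabov, L. Erdős, Eigenstate thermalisation hypothesis for translation invariant spin systems, arXiv:2304.04213.
- [Tr] J. A. Tropp, An introduction to matrix concentration inequalities, *Found. Trends Mach. Learn.* 8 (2015).
- [Ts] N. Tsuji, Strong eigenstate thermalization in Singer-cycle Clifford circuits, arXiv:2611.22391.
- [Vo] D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V, *Invent. Math.* 132 (1998).
- [We] M. Wesle, A counterexample to the weak Gibbs and regularity conjectures, arXiv:2611.06617.
- [Zh] M. Zhandry, How to record quantum queries, and applications to quantum indifferentiability, CRYPTO 2019.
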